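\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\dd}{{\sf d}}
\newcommand{\dv}{\,{\rm d}v_g}
\newcommand{\step}[1]{\medskip\noindent\textit{\underline{#1}.}}

\title[Volume deficits without non-collapsing]{Volume deficits under a lower Ricci bound\\ without non-collapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C21, 53C23, 58J35}
\keywords{Ricci curvature, volume growth, collapse, singular set, heat kernel.}

\begin{document}

\begin{abstract}
On a complete $n$-manifold with $\Ric\ge-(n-1)$, let $\delta_r(x)$ be the relative amount by which the volume of the $r$-ball at $x$ falls short of its hyperbolic value. We prove that the integral of $\delta_r$ over any unit ball is at most $C(n)r$. No lower volume bound is assumed, and the exponent of $r$ is sharp. For $\Ric\ge0$ this is the integral form of Gromov's codimension one volume growth conjecture, whose pointwise form was recently proved by Kong and Zhu. We also obtain volume estimates, uniform under collapse, for the sets where a given number of lines fails to split off, for the thin part, and for the set of small harmonic radius. All of them come from one principle: a Rellich-type inequality for a tensor field bounds the volume of the set where the tensor is large.
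\end{abstract}

\maketitle

\section{Introduction and Main results}

A basic task in the study of lower Ricci curvature bounds is to measure the set on which a manifold fails to look Euclidean at a prescribed scale. For non-collapsed spaces there is a rich theory, due to Cheeger and Colding \cite{CC96,CC97}, Cheeger and Naber \cite{CN13}, and Cheeger, Jiang and Naber \cite{CJN}. Its constants depend on a lower volume bound. In Alexandrov geometry, Li and Naber \cite{LN} obtained estimates for singular sets which need no such bound. Under a Ricci bound alone, much less is known about collapsed balls.

Throughout the paper $(M,g)$ is a complete connected Riemannian manifold without boundary, of dimension $n\ge2$. We write $B_x(r)$ for the open geodesic ball and $V_x(r)$ for its volume. The volume of an $r$-ball is $\omega_nr^n$ in $\mathbb R^n$, and is denoted by ${\sf v}(r)$ in hyperbolic space. If $\Ric\ge-(n-1)$, the \textit{volume deficit}
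$$\delta_r(x)=1-\frac{V_x(r)}{{\sf v}(r)}$$
belongs to $[0,1)$. For small $r$, it is small precisely when $B_x(r)$ is close to a Euclidean ball, see \cite{Colding,CC96}. Thus $\{\delta_r\ge\varepsilon\}$ is the effective singular set at scale $r$.

Two kinds of results are available. The first kind concerns non-collapsed balls. By \cite{CJN},
\begin{equation}\label{CJN}
V_p(1)\ge v>0\quad\Longrightarrow\quad \Vol\big(\{\delta_r\ge\varepsilon\}\cap B_p(1)\big)\le C(n,v,\varepsilon)\,r^2 .
\end{equation}
Integrals of the deficit were studied on Alexandrov spaces by Kapovitch, Lytchak and Petrunin \cite{KLP}, and on non-collapsed ${\sf RCD}$ spaces by Bru\`e, Mondino and Semola \cite{BMS}; see also \cite{Int}.

The second kind allows collapse, but assumes that \textit{every} ball of a given radius is deficient. In 1986, Gromov \cite{Gromov} conjectured that if $\Ric\ge0$, then
\begin{equation}\label{Gromov-gap}
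\sup_{x\in M}V_x(1)<\omega_n\quad\Longrightarrow\quad \sup_{p\in M}V_p(R)=O(R^{n-1}),
\end{equation}
and that a positive lower bound on the scalar curvature improves the growth to $O(R^{n-2})$. Kong and Zhu \cite{KZ} recently proved both statements. The second was proved independently by Ge \cite{Ge} and Antonelli \cite{Antonelli}; for extensions see \cite{Koirala,Qin,Dist}.

These results leave open the case of a collapsed ball in which only some of the small balls are deficient. The problem is whether
\begin{equation}\label{question}
\int_{B_p(1)}\delta_r\dv\le C(n)\,r
\end{equation}
holds for all manifolds with $\Ric\ge-(n-1)$. Inequality \eqref{question} is related to \eqref{Gromov-gap} as Yau's problem \cite{Yau} on the integral of the scalar curvature is related to Gromov's second conjecture. The purpose of this paper is to prove \eqref{question}.

Our first result is the general principle behind the proof. It converts a second order functional inequality into a volume estimate.

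\begin{theorem}\label{th-general} {\rm (Volume bounds from Rellich-type inequalities)}
Assume that $\Ric\ge-(n-1)$. Let $D$ be a measurable, symmetric, non-negative $2$-tensor field on $M$, with eigenvalues $d_1\ge\dots\ge d_n\ge0$, such that
\begin{equation}\label{Rellich}
\int_M D(\nabla\psi,\nabla\psi)\dv\le\int_M\big((\Delta\psi)^2+|\nabla\psi|^2\big)\dv,\qquad\forall\psi\in C_0^\infty(M).
\end{equation}
Then for every $p\in M$, $\lambda>0$ and $j\in\{1,\dots,n\}$ one has
\begin{equation}\label{general-estimate}
\Vol\big(\{d_j\ge\lambda^2\}\cap B_p(1)\big)\le \frac{C(n)}{\lambda}\,V_p(1)^{1-\frac1j}.
\end{equation}
\end{theorem}

For $j=1$ the volume of the ball disappears from \eqref{general-estimate}. We apply this case to the difference between $g$ and the Fisher metric of the heat kernel, and obtain our main result.

\begin{theorem}\label{th-deficit} {\rm (Sharp integral bound for the volume deficit)}
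If $\Ric\ge-(n-1)$, then \eqref{question} holds for every $p\in M$ and $r\in(0,1]$. If $\Ric\ge0$, then
\begin{equation}\label{deficit-nonneg}
\int_{B_p(R)}\Big(1-\frac{V_x(r)}{\omega_nr^n}\Big)\dv(x)\le C(n)\,r\,R^{n-1},\qquad\forall p\in M,\ \ r,R>0.
\end{equation}
For all $0<r\le R$, inequality \eqref{deficit-nonneg} is sharp up to the value of $C(n)$.
\end{theorem}

In particular, \eqref{CJN} holds with $C(n)r/\varepsilon$ on the right-hand side and with no assumption on $V_p(1)$. The loss of one power of $r$ cannot be avoided. Moreover, \eqref{deficit-nonneg} implies \eqref{Gromov-gap} at once, and it also covers deficits which vanish on most of the ball.

There is a companion estimate in each codimension. We say that $B_x(r)$ is \textit{$(m,\varepsilon)$-split} if its pointed Gromov--Hausdorff distance from an $r$-ball in some metric product $\mathbb R^m\times Z$ is less than $\varepsilon r$. Let
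$$S^k_{\varepsilon}(r)=\{x\in M: B_x(r)\ \text{is not}\ (k+1,\varepsilon)\text{-split}\},\qquad 0\le k\le n-1.$$
Only the single scale $r$ enters this definition. The volume of this set is understood as outer measure.

\begin{theorem}\label{th-strata} {\rm (Non-splitting sets)}
If $\Ric\ge-(n-1)$, then for every $p\in M$, $\varepsilon>0$, $r\in(0,1]$ and $k\in\{0,\dots,n-1\}$ one has
\begin{equation}\label{strata-estimate}
\Vol\big(S^k_\varepsilon(r)\cap B_p(1)\big)\le C(n,\varepsilon)\,r\,V_p(1)^{1-\frac1{n-k}}.
\end{equation}
\end{theorem}

When $S^k_\varepsilon(r)=M$, this gives $V_p(1)\le Cr^{n-k}$. That special case is essentially contained in the arguments of \cite{Antonelli,KZ}, which use an induction on the number of split factors and an entropy inequality, respectively. The proof given here uses neither.

The proof of Theorem \ref{th-general} tests \eqref{Rellich} on regularized radial functions and then averages over their centers. Radial test functions are a familiar way of deriving lower volume bounds from Sobolev inequalities, see Ledoux \cite{Ledoux} and Krist\'aly \cite{Kristaly}; here they produce upper bounds. We use that, at each point, the directions of long minimizing geodesics occupy a solid angle at least proportional to $V_p(1)$. Smith \cite{Smith} exploited this fact to bound the Ricci tensor in $L^q$, $q<1/2$, without non-collapsing. The regularization is a penalized form of partial balayage \cite{GS}, a device which has also served as a substitute for the Calder\'on--Zygmund decomposition in weak type estimates for Riesz transforms. In Theorem \ref{th-deficit}, the Fisher metric and its relation to the Nash entropy are taken from Ge \cite{Ge} and Kong and Zhu \cite{KZ}; see also \cite{Ni,Bamler}. We include proofs of the properties we need.

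Section \ref{sec-prel} collects the background material. The three theorems are proved in Sections \ref{sec-general}, \ref{sec-deficit} and \ref{sec-strata}. Section \ref{sec-particular} contains applications, and Section \ref{sec-final} discusses the limits of the results.

\section{Preliminaries}\label{sec-prel}

Unless stated otherwise, we assume that $\Ric\ge-K$, where $K=n-1$. The letter $C$ denotes positive constants depending only on $n$. The Riemannian distance is $\dd$, and $\fint$ denotes an average.

\subsection{Comparison geometry}
By the Bishop--Gromov theorem, $s\mapsto V_x(s)/{\sf v}(s)$ is non-increasing and bounded by $1$. Inside the cut locus, the Jacobian of $\exp_x$ at a vector of length $s$ is at most $(\sinh s/s)^{n-1}$. The Laplacian comparison theorem states that $\Delta\dd(x,\cdot)\le(n-1)\coth\dd(x,\cdot)$ on $M\setminus\{x\}$ in the sense of distributions.

On every ball $B$ of radius $s\le1$ we have Buser's inequalities \cite{Buser,SC}:
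\begin{equation}\label{Poincare}
\fint_B\Big|u-\fint_Bu\Big|^q\le Cs^q\fint_B|\nabla u|^q,\qquad q\in\{1,2\}.
\end{equation}
Integration of Bochner's formula gives
\begin{equation}\label{Bochner}
\int_M\big(|\nabla^2\psi|^2+\Ric(\nabla\psi,\nabla\psi)\big)\dv=\int_M(\Delta\psi)^2\dv,\qquad\psi\in C_0^\infty(M).
\end{equation}
We also use the integration formula for radial functions \cite[Proposition 2.1]{Kristaly}, in the form
\begin{equation}\label{radial}
\int_Me^{-\dd(x,y)^2/4t}\dv(y)=\int_0^\infty\frac{s}{2t}\,e^{-s^2/4t}\,V_x(s)\,{\rm d}s.
\end{equation}

\subsection{Heat kernel}
Let $P_t=e^{t\Delta}$, with kernel $p_t(x,y)$. One has $P_t1=1$, and bounded solutions of the heat equation are determined by their initial values. For $0<t\le1$, the Li--Yau bounds \cite{LY,SC} read
\begin{equation}\label{LY}
\frac{C^{-1}}{V_x(\sqrt t)}\,e^{-\dd(x,y)^2/3t}\le p_t(x,y)\le\frac{C}{V_x(\sqrt t)}\,e^{-\dd(x,y)^2/5t}.
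\end{equation}
Together with volume comparison, they imply
\begin{equation}\label{moment}
\int_Me^{\dd(x,y)^2/10t}\,p_t(x,y)\dv(y)\le C .
\end{equation}
Let $a_t=(1-e^{-2Kt})/K$, so that $a_t\le2t$. The local Poincar\'e inequalities of Bakry and Ledoux \cite[Theorem 4.7.2]{BGL} state that
\begin{equation}\label{BL}
a_t|\nabla P_t\psi|^2\le P_t(\psi^2)-(P_t\psi)^2\le e^{2Kt}a_t\,P_t|\nabla\psi|^2,\qquad\psi\in C_0^\infty(M).
\end{equation}

\begin{proposition}\label{prop-average}
For every measurable $\varphi\ge0$, $t\in(0,1]$ and $p\in M$,
$$\int_{B_p(1)}P_t\varphi\dv\le C\sup_{z\in M}\int_{B_z(1)}\varphi\dv.$$
\end{proposition}

\begin{proof}
The left-hand side equals $\int_M\varphi\,P_t\mathbf 1_{B_p(1)}\dv$. By \eqref{moment},
$$P_t\mathbf 1_{B_p(1)}(y)\le Ce^{-(\dd(p,y)-1)_+^2/10}.$$
Cover $M$ by the unit balls centered at a maximal $1$-separated set. By Bishop--Gromov, at most ${\sf v}(2m+1)/{\sf v}(1/2)\le Ce^{Cm}$ centers lie within distance $m$ of $p$. Summing over the cover proves the claim.
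\end{proof}

\subsection{Almost splitting}
The following form of the Cheeger--Colding theorem is needed only in Section \ref{sec-strata}; see \cite{CC96}, \cite[Lemma 1.21]{CN15} and \cite[Lemma 2.1]{KW}.

\begin{proposition}\label{prop-CC}
For every $\varepsilon>0$ there are $L\ge1$ and $\sigma\in(0,1/(2L)]$, depending only on $n$ and $\varepsilon$, with the following property. Let $r\le\sigma$ and $1\le m\le n$. If $h_1,\dots,h_m$ are harmonic on $B_x(Lr)$ and
$$\fint_{B_x(Lr)}\big|\langle\nabla h_a,\nabla h_b\rangle-\delta_{ab}\big|\le\sigma\qquad\text{for all}\ a,b,$$
then $B_x(r)$ is $(m,\varepsilon)$-split.
\end{proposition}

The cited statements also assume a gradient bound and an integral Hessian bound. These follow on a smaller ball from the above hypothesis and Bochner's formula.

\section{Proof of Theorem \ref{th-general}}\label{sec-general}

Put $B=B_p(1)$, $\Omega=B_p(5)$, $V=V_p(1)$ and $E=\{d_j\ge\lambda^2\}\cap B$. Note that $\Vol(\Omega)\le CV$. For $x\in E$, let $\Pi_x$ be the orthogonal projection of $T_xM$ onto the sum of the eigenspaces of $D$ with eigenvalue at least $\lambda^2$. It depends measurably on $x$, has rank at least $j$, and satisfies
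\begin{equation}\label{projection}
D(\xi,\xi)\ge\lambda^2|\Pi_x\xi|^2,\qquad\xi\in T_xM.
\end{equation}
Since $M$ is complete, $C_0^\infty(M)$ is a core for the Laplacian. By Fatou's lemma, \eqref{Rellich} therefore extends to all $\psi\in W^{1,2}(M)$ with $\Delta\psi\in L^2(M)$.

Fix a smooth $h:[0,\infty)\to\mathbb R$ such that $h'\ge0$, $h'(s)=s$ on $[0,3]$, and $h=0$ on $[4,\infty)$. For $q\in B$ let
$$f_q=h(\dd(q,\cdot)).$$
This function is $C$-Lipschitz and has compact support in $\Omega$. By Laplacian comparison there is $A=A(n)\ge1$ such that
\begin{equation}\label{Lap-f}
\Delta f_q\le A\mathbf 1_\Omega\qquad\text{in the sense of distributions.}
\end{equation}
We estimate the measure of the set of pairs $(x,q)$ for which $\Pi_x\nabla f_q(x)$ is not small, first from below and then from above.

\step{Step 1: Lower bound for fixed $x$}
Let $x\in E$. If $q\in B$ is outside the cut locus of $x$, which is a null set, then $\nabla f_q(x)=-\exp_x^{-1}q$, and this vector has length less than $2$. For $c>0$, the set $\{\xi\in T_xM:|\xi|\le2,\ |\Pi_x\xi|\le2c\}$ has Lebesgue measure at most $Cc^j$. The Jacobian bound for $\exp_x$ gives
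$$\Vol\{q\in B:|\Pi_x\nabla f_q(x)|\le2c\}\le C_1c^j,\qquad C_1=C_1(n).$$
From now on we fix $c=(V/2C_1)^{1/j}$. Then
\begin{equation}\label{lower}
\Vol\{q\in B:|\Pi_x\nabla f_q(x)|>2c\}\ge\frac V2,\qquad\forall x\in E.
\end{equation}

\step{Step 2: Regularization of $f_q$}
Fix $q\in B$ and $\Lambda\ge A$, and write $f=f_q$. We claim that there is $\psi\in W^{1,2}(M)$ such that
\begin{equation}\label{truncation}
\int_M\big((\Delta\psi)^2+|\nabla\psi|^2\big)\dv\le C\Lambda V\qquad\text{and}\qquad\Vol\{|\nabla\psi-\nabla f|>c\}\le\frac{CV}{\Lambda}.
\end{equation}

Consider the bounded linear functional
$$\mu(\varphi)=A\int_\Omega\varphi\dv+\int_M\langle\nabla f,\nabla\varphi\rangle\dv,\qquad\varphi\in W^{1,2}(M).$$
By \eqref{Lap-f}, $\mu(\varphi)\ge0$ whenever $\varphi\ge0$. Let $0\le\chi\in C_0^\infty(M)$ be equal to $1$ near $\overline\Omega$. Applying $\mu$ to $\chi(1-\varphi)$, we obtain
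\begin{equation}\label{mass}
\mu(\varphi)\le{\sf m}:=A\Vol(\Omega)\le CV\qquad\text{whenever}\ \varphi\le1.
\end{equation}

Let $\eta=\min\{1,c^2/\Lambda\}$ and
$$b(s)=\Lambda\max\{-1,\min\{s/\eta,1\}\}+\eta s,\qquad\beta(s)=\int_0^sb.$$
The functional $w\mapsto\int_M(\frac12|\nabla w|^2+\beta(w))\dv-\mu(w)$ is continuous, convex and coercive on $W^{1,2}(M)$. Its minimizer $w$ satisfies
\begin{equation}\label{EL}
\int_M\big(\langle\nabla w,\nabla\varphi\rangle+b(w)\varphi\big)\dv=\mu(\varphi),\qquad\forall\varphi\in W^{1,2}(M).
\end{equation}
The choice $\varphi=\max\{-w,0\}$ shows that $w\ge0$. Hence $b(w)=\Lambda\theta+\eta w$, where $\theta=\min\{w/\eta,1\}$.

Taking $\varphi=\theta$ in \eqref{EL} and using \eqref{mass}, we get
\begin{equation}\label{test-1}
\frac1\eta\int_{\{w<\eta\}}|\nabla w|^2\dv+\Lambda\int_M\theta^2\dv\le{\sf m}.
\end{equation}
Next we take $\varphi=w$. Since $w\le\theta w+\eta$ and $\Lambda\ge A$, we have $A\int_\Omega w\le\Lambda\int_M\theta w+\eta{\sf m}$. Young's inequality then yields
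\begin{equation}\label{test-2}
\frac12\int_M|\nabla w|^2\dv+\eta\int_Mw^2\dv\le\frac12\int_M|\nabla f|^2\dv+\eta{\sf m}\le CV.
\end{equation}

Let $\psi=f-w$. Equation \eqref{EL} says that
$$\Delta\psi=A\mathbf 1_\Omega-\Lambda\theta-\eta w.$$
Thus \eqref{test-1} and \eqref{test-2} give the first inequality in \eqref{truncation}. Since $\theta=1$ on $\{w\ge\eta\}$, relation \eqref{test-1} also gives
$$\Vol\{|\nabla w|>c\}\le\Vol\{w\ge\eta\}+\frac1{c^2}\int_{\{w<\eta\}}|\nabla w|^2\dv\le\frac{\sf m}{\Lambda}+\frac{\eta{\sf m}}{c^2}\le\frac{2{\sf m}}{\Lambda}.$$
This proves the claim.

\step{Step 3: Upper bound for fixed $q$ and conclusion}
By \eqref{Rellich}, \eqref{projection} and \eqref{truncation},
\begin{align*}
\Vol\{x\in E:|\Pi_x\nabla f_q(x)|>2c\}&\le\Vol\{x\in E:|\Pi_x\nabla\psi(x)|>c\}+\Vol\{|\nabla\psi-\nabla f_q|>c\}\\
&\le CV\Big(\frac{\Lambda}{\lambda^2c^2}+\frac1\Lambda\Big).
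\end{align*}
If $\lambda c\ge A$, we choose $\Lambda=\lambda c$. If $\lambda c<A$, we bound the left-hand side by $V\le AV/(\lambda c)$. In both cases,
\begin{equation}\label{upper}
\Vol\{x\in E:|\Pi_x\nabla f_q(x)|>2c\}\le\frac{CV}{\lambda c},\qquad\forall q\in B.
\end{equation}
The map $(x,q)\mapsto\nabla f_q(x)$ is smooth on an open set of full measure, so Fubini's theorem applies on $E\times B$. Comparing \eqref{lower} with \eqref{upper}, we find
$$\Vol(E)\cdot\frac V2\le V\cdot\frac{CV}{\lambda c}.$$
By the choice of $c$, this is \eqref{general-estimate}. \hfill$\square$

\section{Proof of Theorem \ref{th-deficit}}\label{sec-deficit}

For $x\in M$ and $t\in(0,1]$, consider the probability measure ${\rm d}\nu=p_t(x,y)\dv(y)$ and the function $Z(y)=\nabla_x\log p_t(x,y)\in T_xM$. We set
$$F_t(x)=\int_MZ\otimes Z\,{\rm d}\nu,\qquad G_t=a_tF_t,\qquad D_t=g-G_t.$$
The tensor $G_t$ is the normalized Fisher metric.

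\step{Step 1: A Rellich-type inequality for $D_t$}
For $\psi\in C_0^\infty(M)$ we have $\nabla P_t\psi(x)=\int\psi Z\,{\rm d}\nu$. If $e\in T_xM$ is a unit vector, the first inequality in \eqref{BL} gives
$$a_t\Big(\int_M\psi\langle Z,e\rangle\,{\rm d}\nu\Big)^2\le\int_M\psi^2\,{\rm d}\nu.$$
By duality, $Z\in L^2(\nu)$ and $G_t(e,e)\le1$. Hence $0\le D_t\le g$. Applying \eqref{BL} to cut-off functions $0\le\psi_i\le1$ with $\psi_i\to1$ and $\|\nabla\psi_i\|_\infty\to0$, we also see that $\int Z\,{\rm d}\nu=0$.

Let $\xi=\nabla P_t\psi(x)$. The Cauchy--Schwarz inequality and the second inequality in \eqref{BL} imply
\begin{align*}
|\xi|^2=\int_M\big(\psi-P_t\psi(x)\big)\langle Z,\xi\rangle\,{\rm d}\nu&\le\big(e^{2Kt}P_t|\nabla\psi|^2(x)\big)^{1/2}\,G_t(\xi,\xi)^{1/2}\\
&\le\frac12e^{2Kt}P_t|\nabla\psi|^2(x)+\frac12G_t(\xi,\xi).
\end{align*}
Equivalently,
\begin{equation}\label{pointwise}
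D_t(\nabla P_t\psi,\nabla P_t\psi)\le e^{2Kt}P_t|\nabla\psi|^2-|\nabla P_t\psi|^2.
\end{equation}
For $s\ge0$ one has $s(1-e^{-2ts})\le2ts^2$ and $s(1-e^{-ts})^2\le ts^2$. By the spectral theorem,
$$\|\nabla\psi\|_2^2-\|\nabla P_t\psi\|_2^2\le2t\|\Delta\psi\|_2^2\qquad\text{and}\qquad\|\nabla\psi-\nabla P_t\psi\|_2^2\le t\|\Delta\psi\|_2^2.$$
We integrate \eqref{pointwise} over $M$ and use $0\le D_t\le g$. This gives
\begin{align*}
\int_MD_t(\nabla\psi,\nabla\psi)\dv&\le2\int_MD_t(\nabla P_t\psi,\nabla P_t\psi)\dv+2\|\nabla\psi-\nabla P_t\psi\|_2^2\\
&\le6t\|\Delta\psi\|_2^2+2(e^{2Kt}-1)\|\nabla\psi\|_2^2.
\end{align*}
Thus $D_t/(Ct)$ satisfies \eqref{Rellich}. By Theorem \ref{th-general} with $j=1$, the subset of $B_p(1)$ on which the largest eigenvalue of $D_t$ is at least $\tau$ has volume at most $C\sqrt{t/\tau}$. Integrating over $\tau\in(0,1)$, we obtain
\begin{equation}\label{Fisher-L1}
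\int_{B_p(1)}\tr D_t\dv\le C\sqrt t,\qquad\forall p\in M,\ t\in(0,1].
\end{equation}

\step{Step 2: Entropy estimate}
Define
$$H_t(x)=-\int_Mp_t(x,y)\log p_t(x,y)\dv(y),\qquad N_t=H_t-\frac n2\log(4\pi et).$$
By \eqref{LY} and \eqref{moment},
\begin{equation}\label{log-bound}
\int_Mp_s(z,y)\,\big|\log\big(p_s(z,y)V_z(\sqrt s)\big)\big|\dv(y)\le C,\qquad 0<s\le1.
\end{equation}
Volume comparison gives $C^{-1}V_x(1)/{\sf v}(1+\dd(x,z))\le s^{-n/2}V_z(\sqrt s)\le C$. Hence, for fixed $x$, there is a constant $C_x$ such that
\begin{equation}\label{domination}
|N_s(z)|\le C_x\big(1+\dd(x,z)\big),\qquad\forall z\in M,\ s\in(0,1].
\end{equation}
Moreover, $N_s(z)\to0$ as $s\to0$ for every $z$. Indeed, after rescaling distances by $s^{-1/2}$ the heat kernel converges locally uniformly to the Euclidean one, and \eqref{LY} and \eqref{moment} control the tails.

Fix $y\in M$ and $0<s<t\le1$, and let $u_\tau=p_\tau(\cdot,y)$. For $\tau\in[s,t]$, both $u_\tau$ and $|\nabla u_\tau|$ are uniformly bounded, by \eqref{LY} and \eqref{BL}. For $\kappa>0$, the bounded function $W=(u+\kappa)\log(u+\kappa)$ solves
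$$(\partial_\tau-\Delta)W=-\frac{|\nabla u|^2}{u+\kappa}.$$
We apply Duhamel's formula and let $\kappa\to0$, using bounded convergence for $W$ and monotone convergence for the source. The result is
$$P_{t-s}(u_s\log u_s)-u_t\log u_t=\int_s^tP_{t-\tau}\Big(\frac{|\nabla u_\tau|^2}{u_\tau}\Big){\rm d}\tau.$$
Now we integrate in $y$. Fubini's theorem applies on the left by \eqref{log-bound} and \eqref{domination}, and Tonelli's theorem applies on the right. Thus
$$H_t-P_{t-s}H_s=\int_s^tP_{t-\tau}(\tr F_\tau)\,{\rm d}\tau.$$
Since $a_\tau\le2\tau$, we have $\tr F_\tau\ge(n-\tr D_\tau)/(2\tau)$. Therefore
$$N_t-P_{t-s}N_s\ge-\int_s^tP_{t-\tau}(\tr D_\tau)\frac{{\rm d}\tau}{2\tau}.$$
By \eqref{LY}, \eqref{domination} and dominated convergence, $P_{t-s}N_s\to0$ pointwise as $s\to0$. Consequently,
$$-N_t\le\int_0^tP_{t-\tau}(\tr D_\tau)\frac{{\rm d}\tau}{2\tau}.$$
Proposition \ref{prop-average} and \eqref{Fisher-L1} now yield
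\begin{equation}\label{entropy-L1}
\int_{B_p(1)}(-N_t)_+\dv\le C\int_0^t\frac{{\rm d}\tau}{\sqrt\tau}\le C\sqrt t.
\end{equation}

\step{Step 3: From entropy to volume}
Fix $x\in M$, let $t=r^2$, and write $\rho=\dd(x,\cdot)$. Laplacian comparison gives $\Delta\rho^2\le2n+2(n-1)\rho$. The same bound holds for $\Delta\zeta(\rho^2)$ if $\zeta$ is a smooth, concave, non-decreasing truncation of the identity. We integrate against $p_\tau(x,\cdot)$ for $0<\tau<t$, use \eqref{moment}, and remove the truncation. This gives
$$\int_M\rho^2\,{\rm d}\nu\le2nt+Ct^{3/2}.$$
By Jensen's inequality, $H_t(x)\le\int\frac{\rho^2}{4t}{\rm d}\nu+\log\int_Me^{-\rho^2/4t}\dv$. Hence
\begin{equation}\label{Gibbs}
N_t(x)\le Cr+\log I,\qquad\text{where}\quad I=(4\pi t)^{-n/2}\int_Me^{-\rho^2/4t}\dv.
\end{equation}

By \eqref{radial},
$$I=\int_0^\infty{\sf k}(s)\frac{V_x(rs)}{\omega_n(rs)^n}\,{\rm d}s,\qquad{\sf k}(s)=\frac{\omega_n}{2(4\pi)^{n/2}}\,s^{n+1}e^{-s^2/4},\qquad\int_0^\infty{\sf k}=1.$$
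For all $s>0$ we have $V_x(rs)\le{\sf v}(rs)$ and $1\le{\sf v}(rs)/(\omega_n(rs)^n)\le e^{(n-1)rs}$. For $s\ge1$, Bishop--Gromov gives the stronger bound $V_x(rs)\le(1-\delta_r(x)){\sf v}(rs)$. Thus
$$I\le\int_0^\infty{\sf k}(s)e^{(n-1)rs}{\rm d}s-\delta_r(x)\int_1^\infty{\sf k}(s)\,{\rm d}s\le1+Cr-C^{-1}\delta_r(x).$$
Since $\log I\le I-1$, relation \eqref{Gibbs} implies
$$\delta_r(x)\le C\big(-N_{r^2}(x)\big)_++Cr.$$
Integrating over $B_p(1)$, and using \eqref{entropy-L1} and $V_p(1)\le C$, we obtain \eqref{question}.

\step{Step 4: The case $\Ric\ge0$ and sharpness}
If $r\ge R$, then \eqref{deficit-nonneg} follows from $V_p(R)\le\omega_nR^n$. If $r<R$, we apply \eqref{question} to the metric $R^{-2}g$ and use ${\sf v}(s)\ge\omega_ns^n$.

For sharpness, let $0<r\le R$ and let $M=\mathbb R^{n-1}\times S^1$ be flat, with a circle of length $\ell=\omega_nr/(2\omega_{n-1})\le r$. Then $V_x(r)\le\omega_{n-1}r^{n-1}\ell=\omega_nr^n/2$ for every $x$. On the other hand, $V_p(R)\ge\omega_{n-1}(R/2)^{n-1}\ell$. The left-hand side of \eqref{deficit-nonneg} is therefore at least $2^{-n-1}\omega_nrR^{n-1}$. \hfill$\square$

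\section{Proof of Theorem \ref{th-strata}}\label{sec-strata}

Let $L$ and $\sigma$ be given by Proposition \ref{prop-CC}. If $r>\sigma$, then \eqref{strata-estimate} follows from $V_p(1)\le C$. We may thus assume that $r\le\sigma$.

For $x\in M$ put $B'=B_x(2Lr)$. Let $\mathcal H$ be the space of functions $u\in W^{2,2}_{\rm loc}(B')$, modulo constants, for which
$${\sf a}(u)=\int_{B'}|\nabla u|^2\dv\qquad\text{and}\qquad{\sf b}(u)=r^2\int_{B'}|\nabla^2u|^2\dv$$
are finite. By \eqref{Poincare}, it is a Hilbert space for the quadratic form ${\sf a}+{\sf b}$.

\step{Step 1: Almost affine functions give a splitting}
We claim that there is $\gamma=\gamma(n,\varepsilon)>0$ with the following property: if ${\sf b}\le\gamma^2{\sf a}$ on a $(k+1)$-dimensional subspace of $\mathcal H$, then $B_x(r)$ is $(k+1,\varepsilon)$-split.

Choose a basis $u_1,\dots,u_{k+1}$ of this subspace with $\fint_{B'}\langle\nabla u_a,\nabla u_b\rangle=\delta_{ab}$. Then $\fint_{B'}|\nabla\langle\nabla u_a,\nabla u_b\rangle|\le2\gamma/r$, so \eqref{Poincare} gives
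\begin{equation}\label{Gram}
\fint_{B'}\big|\langle\nabla u_a,\nabla u_b\rangle-\delta_{ab}\big|\le CL\gamma.
\end{equation}

Suppose that $B'=M$. Then $M$ is compact, and integration by parts together with \eqref{Poincare} yields
$${\sf a}(u_1)=-\int_M\Big(u_1-\fint_M u_1\Big)\Delta u_1\dv\le CL\gamma\,{\sf a}(u_1).$$
This is impossible for small $\gamma$. Hence there is a point $y$ with $\dd(x,y)=3Lr/2$. The ball $B_y(Lr/2)$ lies in $B'\setminus B_x(Lr)$ and has volume at least $C^{-1}\Vol(B')$. By \eqref{Poincare}, it follows that $\|w\|_2\le CLr\|\nabla w\|_2$ for all $w\in W_0^{1,2}(B_x(Lr))$.

Let $w_a\in W_0^{1,2}(B_x(Lr))$ solve $\Delta w_a=\Delta u_a$. Since $\|\nabla w_a\|_2^2=-\int w_a\Delta u_a$, we have
$$\|\nabla w_a\|_2\le CLr\|\Delta u_a\|_{L^2(B')}\le CL\gamma\Vol(B')^{1/2}.$$
By this bound and \eqref{Gram}, the harmonic functions $h_a=u_a-w_a$ satisfy the hypothesis of Proposition \ref{prop-CC} when $\gamma$ is small. The claim follows.

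\step{Step 2: A local inequality on non-split balls}
Let $x\in S^k_\varepsilon(r)$. Let $T$ be the bounded self-adjoint operator on $\mathcal H$ which represents ${\sf a}$ with respect to ${\sf a}+{\sf b}$. Denote by $\mathcal V_x$ its spectral subspace for the interval $((1+\gamma^2)^{-1},1]$.

On $\mathcal V_x$ one has ${\sf b}\le\gamma^2{\sf a}$, so $\dim\mathcal V_x\le k$ by Step 1. On the orthogonal complement one has ${\sf a}\le\gamma^{-2}{\sf b}$. The two subspaces are also orthogonal for ${\sf b}$. Therefore
\begin{equation}\label{local}
\inf_{v\in\mathcal V_x}\int_{B_x(2Lr)}|\nabla\psi-\nabla v|^2\dv\le\frac{r^2}{\gamma^2}\int_{B_x(2Lr)}|\nabla^2\psi|^2\dv,\qquad\forall\psi\in C_0^\infty(M).
\end{equation}

\step{Step 3: Patching}
Let $x_1,\dots,x_m$ be a maximal $r$-separated subset of $S^k_\varepsilon(r)\cap B_p(1)$. This set is covered by $U=\bigcup_iB_{x_i}(r)$. By volume comparison, each point of $M$ belongs to at most $C(n,\varepsilon)$ of the balls $B_{x_i}(2Lr)$.

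For $y\in U$, let $i$ be the first index such that $y\in B_{x_i}(r)$. Let $\Pi_y$ be the orthogonal projection of $T_yM$ onto $\{\nabla v(y):v\in\mathcal V_{x_i}\}^\perp$, where we use Borel representatives for the gradients of a basis of $\mathcal V_{x_i}$. Its rank is at least $n-k$. Set $\Pi=0$ outside $U$.

Summing \eqref{local} over $i$ and using \eqref{Bochner}, we obtain
$$\int_M|\Pi\nabla\psi|^2\dv\le C(n,\varepsilon)\,r^2\int_M\big((\Delta\psi)^2+|\nabla\psi|^2\big)\dv.$$
We apply Theorem \ref{th-general} to $D=\Pi/(C(n,\varepsilon)r^2)$ with $j=n-k$. It bounds $\Vol(U\cap B_p(1))$ by the right-hand side of \eqref{strata-estimate}. \hfill$\square$

\section{Particular cases and applications}\label{sec-particular}

\subsection{Volume growth with exceptional sets}
The hypotheses of Gromov-type growth estimates need only hold on a part of the ball.

\begin{theorem}\label{th-growth}
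Let $\Ric\ge0$, $p\in M$, $R,\varepsilon>0$ and $\theta\in(0,1]$.
\begin{itemize}
\item[(i)] The set $\{x\in B_p(R):V_x(1)\le(1-\varepsilon)\omega_n\}$ has volume at most $C(n)\varepsilon^{-1}R^{n-1}$.
\item[(ii)] If $\Vol(S^k_\varepsilon(r)\cap B_p(R))\ge\theta V_p(R)$ for some $r>0$, then $V_p(R)\le C(n,\varepsilon)(r/\theta)^{n-k}R^k$.
\end{itemize}
\end{theorem}

\begin{proof}
Statement (i) follows from \eqref{deficit-nonneg} and Chebyshev's inequality. Statement (ii) follows from Bishop's inequality if $r\ge R$. If $r<R$, Theorem \ref{th-strata} for the metric $R^{-2}g$ gives
$$\theta V_p(R)\le C(n,\varepsilon)\,r\,R^{\frac{k}{n-k}}\,V_p(R)^{1-\frac1{n-k}},$$
which is the claim.
\end{proof}

\subsection{The Euclidean scale of a collapsed ball}
Theorem \ref{th-deficit} shows that the scale at which most of a unit ball becomes almost Euclidean is at least linear in its volume. Indeed, let $\Ric\ge-(n-1)$ and $\varepsilon\in(0,1)$. By Chebyshev's inequality there is $c(n)>0$ such that
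$$\Vol\big(\{\delta_r\le\varepsilon\}\cap B_p(1)\big)\ge\frac12V_p(1)\qquad\text{whenever}\quad r\le c(n)\,\varepsilon\,V_p(1).$$
The flat cylinders of Section \ref{sec-deficit} show that no smaller power of $V_p(1)$ is possible.

\subsection{Thin parts and the harmonic radius}
Let ${\rm sys}(x)\in(0,\infty]$ be the infimum of the lengths of non-contractible loops based at $x$. Let $r_h(x)$ be the $C^1$ harmonic radius, as defined in \cite{CN15}.

\begin{theorem}\label{th-thin}
Let $p\in M$ and $s>0$.
\begin{itemize}
\item[(i)] If $\Ric\ge-(n-1)$, then $\Vol(\{{\rm sys}<s\}\cap B_p(1))\le C(n)s$.
\item[(ii)] If $|\Ric|\le n-1$, then $\Vol(\{r_h<s\}\cap B_p(1))\le C(n)s$.
\end{itemize}
In both cases the exponent of $s$ is sharp.
\end{theorem}

\begin{proof}
Since $V_p(1)\le C$, only small $s$ has to be considered.

(i) We use a classical covering argument, cf.\ \cite{And-top}. Choose $\kappa=\kappa(n)\in(0,1]$ such that ${\sf v}((1+\kappa)r)\le\frac32{\sf v}(r)$ for $r\le1$, and let $r=s/\kappa\le1$. If ${\rm sys}(x)<s$, a non-trivial deck transformation $\alpha$ of the universal cover moves a lift $\tilde x$ of $x$ by less than $\kappa r$. Lift $B_x(r)\setminus{\rm Cut}(x)$ along minimizing geodesics to a set $W\subset B_{\tilde x}(r)$. The sets $W$ and $\alpha W$ are disjoint, have volume $V_x(r)$, and lie in $B_{\tilde x}((1+\kappa)r)$. Thus $2V_x(r)\le\frac32{\sf v}(r)$, that is, $\delta_r(x)\ge\frac14$. Now apply \eqref{question}.

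(ii) Anderson's $\varepsilon$-regularity theorem \cite{And} provides $\varepsilon_0(n),c(n)>0$ such that $r\le\varepsilon_0$ and $\delta_r(x)\le\varepsilon_0$ imply $r_h(x)\ge c(n)r$. Apply \eqref{question} with $r=s/c(n)$.

Sharpness follows by considering $\mathbb R^{n-1}\times S^1$ with a circle of length $s/2$.
\end{proof}

\begin{remark}\rm
By \eqref{Bochner}, the tensor $D=g+\Ric/(n-1)$ satisfies \eqref{Rellich}. Theorem \ref{th-general} then gives $\Vol(\{|\Ric|\ge\lambda^2\}\cap B_p(1))\le C(n)/\lambda$. This recovers the uniform $L^q$ bounds, $q<1/2$, of Smith \cite{Smith}.
\end{remark}

\section{Final comments}\label{sec-final}

\subsection{Limit spaces}
The constants in Theorem \ref{th-deficit} depend only on $n$. By volume convergence \cite{Colding,CC97}, inequality \eqref{question} therefore holds, with respect to $\mathcal H^n$ and with the same constant, on every non-collapsed limit of complete $n$-manifolds with $\Ric\ge-(n-1)$.

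\subsection{Higher codimension}
The volume exponent in \eqref{strata-estimate} is optimal. To see this, let $M=\mathbb R^k\times T^{n-k}$, where $T^{n-k}$ is a flat cubical torus of diameter $\varepsilon r$. If $\varepsilon$ is small in terms of $n$, a comparison of packing numbers shows that no $r$-ball is $(k+1,\varepsilon)$-split. Both sides of \eqref{strata-estimate} are then comparable to $r^{n-k}$.

When $n-k\ge2$ and $V_p(1)$ is bounded below, the rate in $r$ is not optimal, as \eqref{CJN} shows. We do not determine the best rate which is uniform under collapse in these codimensions.

\subsection{Scalar curvature}
For fixed $x$ and $r\to0$, the deficit $\delta_r(x)$ is of order $r^2$, while the right-hand side of \eqref{question} is linear in $r$. Hence Theorem \ref{th-deficit} gives no bound on the integral of the scalar curvature. Thin flat cylinders show that no bound of order $r^2$ for the integral of $\delta_r$ can be uniform under collapse.

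\end{document}
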